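# The singularity probability of random regular digraphs of fixed degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d\ge3$. We prove that the adjacency matrix of a random $d$-regular digraph on $n$ vertices is singular with probability $(1+o(1))\,d!\,(1-1/d)^d\,n^{-(d-2)}$. The best previous upper bound was $n^{-1/3+o(1)}$, due to Nguyen and Pan, who conjectured the order $n^{-(d-2)}$. We also determine the asymptotic probability of corank at least $k$, for every fixed $k$.

## 1. Introduction

Fix $d\ge 3$. Let $M$ be uniform among the $n\times n$ zero-one matrices with all row and column sums equal to $d$. We may either require the diagonal to vanish (no loops) or leave it unrestricted. All our results hold in both models.

**Previous results.** Huang [9], Mészáros [14] and Nguyen and Wood [17] showed that $M$ is nonsingular with probability tending to one. Huang obtained a polynomial rate, with exponent $\min\{1/4,(d-2)/(2d)\}$. Nguyen and Pan [16] improved this to
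$$\mathbb P(\det M=0)\le n^{-1/3+o(1)}.$$
They conjectured that the true order is $n^{-(d-2)}$, with equal rows or columns as the main cause. To our knowledge theirs is the best bound known for fixed $d$; see the recent account in [11].

For large $d$, Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef [12] proved $\mathbb P(\operatorname{corank}M\ge2)=O(\log^2d/\log n)$. Exponential bounds are known when $d$ is proportional to $n$ [10, 11]. The recent small singular value estimate of He and Huang [7] concerns nonzero shifts of $M$ and has failure probability $o(1)$.

**New results.** We prove the conjecture of Nguyen and Pan, find the leading constant, and treat every fixed corank. Put $\theta_d=\frac{d!}{2}(1-1/d)^d$.

**Theorem 1.** *Fix $d\ge3$, $k\ge1$ and $\eta>0$. Then*
$$\mathbb P(\operatorname{corank}_{\mathbb R}M\ge k)=\frac{2}{k!}\Big(\frac{\theta_d}{n^{d-2}}\Big)^k\big(1+O(n^{-1+\eta})\big).$$
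*In particular,*
$$\mathbb P(\det M=0)=d!\,(1-1/d)^d\,n^{-(d-2)}+O(n^{-(d-1)+\eta}).$$
*The probability that $M$ is singular but has neither two equal rows nor two equal columns is $O(n^{-(d-1)+\eta})$.*

For $d=3$ the singularity probability is thus asymptotic to $16/(9n)$.

Let $T_k$ be the event that the matrix or its transpose has $k$ pairs of equal columns whose $k$ supports are pairwise disjoint. This event forces corank at least $k$.

**Theorem 2.** *Fix $d\ge3$, $k\ge1$ and $\varepsilon\in(0,1)$. Uniformly over primes $q$ with*
$$d<q\le n^{(d-1)(1-\varepsilon)},\tag{1}$$
*we have*
$$\mathbb P(\operatorname{corank}_{\mathbb F_q}M\ge k,\ T_k^c)=O\Big(n^{-k(d-2)-1}+\sum_{j=0}^{k-1}q^{j-k}n^{-j(d-2)}\Big).$$

**Proposition 3.** $\mathbb P(T_k)=\frac2{k!}(\theta_d\,n^{2-d})^k(1+O(1/n))$.

*Proof of Theorem 1.* Assume $\eta<1$, and choose a prime $q$ between $\frac12n^{d-1-\eta}$ and $n^{d-1-\eta}$. Reduction modulo $q$ cannot decrease the corank. The bound in Theorem 2 is $O(n^{-k(d-2)-1+\eta})$. Now apply Proposition 3. ∎

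**Method.** We count kernel vectors modulo a prime, as in [9, 14, 16, 17]. The quantitative proofs in [9, 16] use a local limit theorem for the frequencies of the $q$ residues in a vector. This needs $q$ much smaller than $n$, whereas we need $q\gg n^{d-2}$.

We instead study the probability that a random arrangement of $dm$ given residues into $m$ rows has all row sums zero. Section 3 bounds this function in $L^d$ by an entropy argument. Section 4 approximates it in $L^d$ by two explicit terms. Since each column meets only $d$ rows, the $L^d$ norm controls the effect of the error on the whole matrix (Section 5). In Section 6 we resample a set of well separated rows and show that, up to a negligible error, the two terms count only left and right kernel vectors of bounded support.

## 2. Notation and standard tools

In Sections 2–6, $q$ is a prime satisfying (1), $G=\mathbb F_q$, and kernels are taken over $G$. We assume $n$ is large. Constants may depend on the fixed parameters, but not on $n$, $m$ or $q$. Logarithms are natural. We write $H$, $D$ and $\operatorname{tv}$ for entropy, relative entropy and total variation distance.

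Let $Z=\{y\in G^d:y_1+\dots+y_d=0\}$. We view $y\in G^{dm}$ as $m$ rows of length $d$. For a uniform permutation $\pi$ of all $dm$ coordinates, set
$$p_m(y)=\mathbb P_\pi(\pi y\in Z^m),\qquad \phi_m=q^mp_m,\qquad \phi_0=1.$$
Norms of functions on $G^{N}$ refer to the uniform probability measure. A set or function is *symmetric* if it is invariant under all coordinate permutations. A vector in $G^N$ is *$\delta$-flat* if it differs from some constant vector in at most $\delta N$ coordinates.

The *shuffle* $X^*$ of a random vector $X\in G^N$ is obtained by applying an independent uniform permutation to its $N$ coordinates. We use the same notation for laws. Since $Q^*$ is a symmetric function,
$$H(Q^*)-H(Q)=D(Q\|Q^*)\ge0.\tag{2}$$

We use the following standard facts.

**(F1)** If $X,X'\in G^N$ are coupled with expected Hamming distance $t$, then $|H(X)-H(X')|\le t\log(qn)+N/n$. This follows from Fano's inequality in each coordinate, since the binary entropy of $x$ is at most $x\log(e/x)\le x\log n+1/n$.

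**(F2)** (Marton [13].) A law $Q$ on $Z^b$ can be coupled with a product law $\nu^{\otimes b}$ so that the expected number of differing rows is at most $\sqrt{b\,D(Q\|\nu^{\otimes b})}$.

**(F3)** (Hoeffding [8].) Sample $b$ terms without replacement from a list of numbers in $[0,1]$ with mean at least $x$. The sample mean is at most $x/2$ with probability at most $e^{-bx^2/2}$.

**(F4)** (Finner [5].) Let $f_\ell\ge0$ be functions of a family of independent variables, each variable being used by at most $d$ of the functions. Then $\mathbb E\prod_\ell f_\ell\le\prod_\ell\|f_\ell\|_d$.

## 3. An $L^d$ estimate

Let $\nu$ be a symmetric law on $Z$ with one-coordinate marginal $\mu$. For each $i\le d$, the function $P_i(y)=\prod_{j\ne i}\mu(y_j)$ is a probability law on $Z$. Set
$$\Delta(\nu)=\operatorname{tv}(\nu,P_i),$$
which does not depend on $i$. Let $u_Z$ be the uniform law on $Z$. The first lemma is a stability statement in the spirit of Fournier [6].

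**Lemma 4.** $\min\{1-\max_x\mu(x),\ \operatorname{tv}(\nu,u_Z)\}\le64d\,\Delta(\nu)$.

*Proof.* We may assume $\Delta=\Delta(\nu)\le1/64$. Write $\mu+t$ for a translate of $\mu$. The function $\tau(t)=\operatorname{tv}(\mu+t,\mu)$ is even and subadditive. Let $X\sim\mu$, and let $\check\mu$ be the law of $-X$.

Under both $P_1$ and $P_2$, the coordinates $y_3,\dots,y_d$ are independent with law $\mu$. Condition on them and call their sum $s$. Then $y_1+s$ has law $\check\mu$ under $P_1$ and law $\mu+s$ under $P_2$. Hence
$$\mathbb E\operatorname{tv}(\mu+s,\check\mu)=\operatorname{tv}(P_1,P_2)\le2\Delta.$$
Replacing $y_3$ by an independent copy $y_3'$ and using the triangle inequality gives $\mathbb E\tau(y_3-y_3')\le4\Delta$. So some $x_0$ satisfies $\mathbb E\tau(X-x_0)\le4\Delta$.

Given $t$, couple $X,X'\sim\mu$ so that $X'=X+t$ with probability $1-\tau(t)$. On that event $\tau(t)\le\tau(X-x_0)+\tau(X'-x_0)$. Therefore $(1-\tau(t))\tau(t)\le8\Delta$, and so
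$$\tau(t)\le1/2\quad\Longrightarrow\quad\tau(t)\le16\Delta\le1/4.$$
By subadditivity, $\{t:\tau(t)\le1/2\}$ is a subgroup of $G$. Since $q$ is prime, it is $\{0\}$ or $G$.

In the first case, Markov's inequality gives $\mathbb P(X\ne x_0)\le8\Delta$. In the second, averaging over $t$ shows that $\mu$ is within $16\Delta$ of uniform, so $\operatorname{tv}(\nu,u_Z)\le\Delta+16(d-1)\Delta$. ∎

Put $b=\lceil n^{1-\varepsilon/2}\rceil$. For a law $Q$ on $Z^b$, define
$$F(Q)=dH(Q)-(d-1)H(Q^*).$$

**Lemma 5.** $F(\nu^{\otimes b})\le-b\Delta(\nu)^2+O(bn^{-\varepsilon/12})$.

*Proof.* Let $\sigma_j=(\nu^{\otimes j})^*$, and let $\lambda_j$ be the law of its first $d$ coordinates. Since $(\nu\otimes\sigma_{j-1})^*=\sigma_j$, identity (2) and data processing give
$$H(\sigma_j)-H(\sigma_{j-1})-H(\nu)=D(\nu\otimes\sigma_{j-1}\|\sigma_j)\ge D(\nu\|\lambda_j).$$
Sum over $j$. With $\beta=1-1/d$, this yields
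$$F(\nu^{\otimes b})\le d\sum_{j=1}^b\mathbb E_\nu\log\frac{\lambda_j^\beta}{\nu}.\tag{3}$$
Each summand is at most $H(\nu)=O(\log n)$. So the terms with $j\le n^{1-3\varepsilon/4}$ fit into the stated error. Assume from now on that $j>n^{1-3\varepsilon/4}$.

Partition the first $d$ shuffled coordinates according to the rows they came from. A given partition $\mathcal P$ with $r$ parts occurs with probability at most $(d/j)^{d-r}$. Conditional on it, the coordinates have law
$$\nu_{\mathcal P}(y)=\prod_{B\in\mathcal P}\nu_B(y_B),$$
where $\nu_B$ is the marginal of $\nu$ on $B$. Let $\mu_B$ be the law of the coordinate sum under $\nu_B$. Each value of this sum is attained by $q^{|B|-1}$ vectors, so Hölder's inequality gives
$$\sum_{y\in Z}\nu_{\mathcal P}(y)^\beta\le q^{(d-r)/d}\sum_{\sum_Bs_B=0}\ \prod_B\mu_B(s_B)^\beta\le q^{(d-r)/d}.$$
For the last step, note that $\beta\ge1-1/r$. By the AM–GM inequality (as in [9]), the product is at most $\frac1r\sum_{B'}\prod_{B\ne B'}\mu_B(s_B)$, which sums to $1$.

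The partition into singletons gives $\nu_{\mathcal P}^\beta=\prod_iP_i^{1/d}$ on $Z$. Since $x\mapsto x^\beta$ is subadditive, on $Z$ we have
$$\lambda_j^\beta\le\prod_{i=1}^dP_i^{1/d}+\omega,$$
where $\omega\ge0$ and, by (1),
$$\sum_Z\omega\le C\sum_{r=1}^{d-1}(n^{1-\varepsilon}/j)^{\beta(d-r)}=O(n^{-\varepsilon/6}).$$
Now use $\log x\le2(\sqrt x-1)$, AM–GM and Cauchy–Schwarz:
$$\mathbb E_\nu\log\frac{\lambda_j^\beta}{\nu}\le2\Big(\frac1d\sum_{i=1}^d\sum_Z\sqrt{\nu P_i}-1\Big)+2\Big(\sum_Z\omega\Big)^{1/2}\le-\Delta(\nu)^2+O(n^{-\varepsilon/12}).$$
The last step uses $\sum\sqrt{PQ}\le1-\frac12\operatorname{tv}(P,Q)^2$. Substituting into (3) proves the lemma. ∎

**Proposition 6.**

1. *For $0\le m\le n$, we have $\|\phi_m\|_d\le\exp(O(n^{1-\varepsilon/12}))$.*
2. *Fix $\delta,\gamma\in(0,1)$, and let $n/\log^6n\le m\le n$. Let $\Omega$ be the set of $y\in G^{dm}$ that are not $\delta$-flat and satisfy $\phi_m(y)>e^{\gamma m}$. Then $\|\phi_m1_\Omega\|_d\le\exp(-cm/\log^2n)$ for a constant $c>0$.*

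*Proof.* For now let $\Omega$ be any symmetric set for which
$$\Sigma:=\|\phi_m1_\Omega\|_d^d=\sum_{y\in\Omega}p_m(y)^d$$
is positive. A proportion $p_m(y)$ of the orbit of $y$ lies in $Z^m$. Hence $p_m^{d-1}/\Sigma$ is a probability law on $\Omega\cap Z^m$, and its shuffle is $p_m^d/\Sigma$ on $\Omega$.

Let $Y=(Y_1,\dots,Y_m)$ have the first of these laws, and put $\Lambda=-\mathbb E\log p_m(Y)$. Then
$$H(Y)=\log\Sigma+(d-1)\Lambda,\qquad H(Y^*)=\log\Sigma+d\Lambda.\tag{4}$$
In particular, $\log\Sigma=dH(Y)-(d-1)H(Y^*)$.

We reduce to independent rows by conditioning, a version of the pinning argument in [15, 3]. Split the rows into $L=\lfloor m/b\rfloor$ consecutive blocks $W_1,\dots,W_L$ of $b$ rows each, with fewer than $b$ rows left over. Let $Q_a$ be the conditional law of $W_a$ given the earlier blocks $W_{<a}$.

The law of $Y$ is invariant under permutations of rows and within rows. So all rows under $Q_a$ have the same symmetric law $\nu_a$. Also, $h_i=H(Y_i\mid Y_{<i})$ is nonincreasing. Put $D_a=D(Q_a\|\nu_a^{\otimes b})=bH(\nu_a)-H(Q_a)$. Then
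$$\sum_a\mathbb ED_a\le b\sum_a(h_{(a-1)b+1}-h_{ab})\le b\log|Z|.\tag{5}$$

Shuffling each block independently and then shuffling everything produces the law of $Y^*$. By (2),
$$H(Y^*)\ge H(W_1^*,\dots,W_L^*)\ge\sum_aH(W_a^*\mid W_{<a})=\sum_a\mathbb EH(Q_a^*).$$
Also $H(Y)\le\sum_a\mathbb EH(Q_a)+b\log|Z|$. Therefore
$$\log\Sigma\le\sum_a\mathbb EF(Q_a)+O(b\log n).$$

Couple $Q_a$ with $\nu_a^{\otimes b}$ by (F2), and couple their shuffles by using the same permutation. By (F1),
$$F(Q_a)\le F(\nu_a^{\otimes b})+O\big(\sqrt{bD_a}\,\log n+b/n\big).$$
By (5) and Cauchy–Schwarz, the expected errors sum to $O(\sqrt{nb}\,\log^{3/2}n)$. Lemma 5 now gives
$$\log\Sigma\le-b\sum_a\mathbb E\Delta(\nu_a)^2+O(n^{1-\varepsilon/12}).\tag{6}$$
Taking $\Omega=G^{dm}$ proves part 1.

For part 2, we may assume that $\Omega$ is nonempty. Its definition gives $\Lambda\le m(\log q-\gamma)$. By (4) and (6),
$$H(Y)\le m\log|Z|-2\gamma m+o(m).$$
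By (5), $H(Y)\ge b\sum_a\mathbb EH(\nu_a)-o(m)$. Let expectations now include a uniform choice of $a\le L$. Then $\mathbb E[\log|Z|-H(\nu_a)]\ge\gamma$, and (F1) gives
$$\mathbb E\operatorname{tv}(\nu_a,u_Z)\ge c/\log n.\tag{7}$$

Let $\mathcal A$ be the event that the one-coordinate marginal of $\nu_a$ has an atom of mass at least $1-\delta/4$. Given $\mathcal A$, the block $W_a$ is $(\delta/2)$-flat with probability at least $1/2$, by Markov's inequality. But $Y$ is never $\delta$-flat, and its rows are exchangeable. So (F3) and a union bound over the $q$ constants give $\mathbb P(\mathcal A)\le2qe^{-b\delta^2/2}$.

Outside $\mathcal A$, Lemma 4 gives $64d\,\Delta(\nu_a)\ge(\delta/4)\operatorname{tv}(\nu_a,u_Z)$. With (7), this shows that $\mathbb E\Delta(\nu_a)^2\ge c'/\log^2n$. Part 2 follows from (6). ∎

## 4. Approximation by flat vectors and flat frequencies

The next lemma iterates a known martingale inequality [18]. We include the proof.

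**Lemma 7.** *Let $f=\sum_If_I$ be a real function on $G^N$. Suppose that $f_I$ depends only on the coordinates in $I$ and has mean zero in each of them. Then*
$$\|f\|_d^2\le\sum_I(d-1)^{|I|}\|f_I\|_d^2.$$

*Proof.* Suppose $\mathbb E[X'\mid X]=0$ and $X\not\equiv0$. The function $t\mapsto\|X+tX'\|_d^2$ is positive and has derivative zero at $0$. By Hölder's inequality, its second derivative is at most
$$2(d-1)\|X+tX'\|_d^{2-d}\ \mathbb E\big[|X+tX'|^{d-2}X'^2\big]\le2(d-1)\|X'\|_d^2.$$
Hence $\|X+X'\|_d^2\le\|X\|_d^2+(d-1)\|X'\|_d^2$, which also holds when $X\equiv0$. Apply this with $X=\sum_{I\not\ni1}f_I$ and $X'=\sum_{I\ni1}f_I$. Repeat on each piece with coordinates $2,\dots,N$. ∎

Write $e_q(x)=e^{2\pi ix/q}$. For $w\in G^m$, let $\tilde w\in G^{dm}$ repeat each $w_i$ across row $i$, and put
$$K_w(y)=\mathbb E_\pi\, e_q(\langle\tilde w,\pi y\rangle).$$
Then $\phi_m=\sum_wK_w$. Given $\delta$, let $S$ be the set of $\delta$-flat vectors in $G^{dm}$. Define symmetric functions $\psi_m$ and $g_m$ by
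$$\psi_m=\sum_{w\ \delta\text{-flat}}K_w,\qquad\phi_m=\phi_m1_S+\psi_m+g_m.\tag{8}$$
Sorting frequencies by the multiplicities of their entries, as we do below, is also central in [4].

**Proposition 8.** *Let $\delta>0$ be fixed and sufficiently small in terms of $d$. For $n/\log^6n\le m\le n$,*
$$\|g_m\|_d\le\exp(-cm/\log^2n).$$

*Proof.* Assume $\delta\le1/10$, and put $t_0=m/\log^2n$.

*Step 1: there is a constant $c_1\in(0,1)$ with $\|\phi_m-\psi_m\|_2\le e^{-c_1m}$.*

The function $K_w$ depends only on the type $\mathbf m=(m_\xi)_{\xi\in G}$ of $w$, where $m_\xi$ is the number of entries equal to $\xi$. There are $N_{\mathbf m}=\binom m{\mathbf m}$ vectors of this type. For each, $K_w$ is the average of $\binom{dm}{d\mathbf m}\ge N_{\mathbf m}^d$ distinct characters. Different types use disjoint sets of characters. So Parseval's identity gives
$$\|\phi_m-\psi_m\|_2^2\le\sum_{\mathbf m\text{ not flat}}N_{\mathbf m}^{-(d-2)}.$$

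If the type is not flat, some subcollection of the $m_\xi$ has sum $s\in[\delta m,(1-\delta)m]$. Then $N_{\mathbf m}\ge\binom ms\ge2^{\delta m}$. It therefore suffices to show that
$$\sum_{\mathbf m}N_{\mathbf m}^{-(d-2-\varepsilon)}\le e^{o(m)}.$$

At most $\binom qr\binom mr$ types have exactly $r$ nonzero entries. Each satisfies $N_{\mathbf m}\ge m!/(m-r+1)!\ge(m/e)^{r-1}$. There are only $e^{O(t_0\log n)}=e^{o(m)}$ types with $r\le t_0$. Each $r>t_0$ contributes at most
$$\Big(\frac{e^2qm}{r^2}\Big)^r\Big(\frac em\Big)^{(d-2-\varepsilon)(r-1)}\le m^d\Big(\frac{Cq\log^4n}{m^{d-1-\varepsilon}}\Big)^r\le m^d,$$
because $q\le n^{d-1-2\varepsilon}$. This completes Step 1.

*Step 2: $\psi_m=f_1+f_2$, where $\|f_1\|_\infty\le e^{o(m)}$ and $\|f_2\|_d\le e^{-t_0/2}$.*

Let $\chi=q1_Z-1$ on $G^d$. It has mean zero in each coordinate. A flat $w$ is uniquely a constant vector plus a vector with at most $\delta m$ nonzero entries. Summing over both gives
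$$\psi_m(y)=q\,1\{\textstyle\sum_iy_i=0\}\displaystyle\sum_{0\le t\le\delta m}\Psi_t(y),$$
where
$$\Psi_t(y)=\binom mt\binom{dm}{dt}^{-1}\sum_{|I|=dt}\kappa_t(y_I)$$
and $\kappa_t$ is the average of $\chi^{\otimes t}$ over all permutations of its $dt$ arguments. Let $f_1$ consist of the terms with $t\le t_0$, and $f_2$ of the rest. Since $|\Psi_t|\le(mq)^t$, we have $\|f_1\|_\infty\le e^{o(m)}$.

Expanding $\chi^{\otimes t}$ writes $\kappa_t$ as a signed sum of $2^t$ terms. Each term is an average of copies of some $\phi_j$, $j\le t$, evaluated on subsets of the coordinates. Proposition 6(1) gives
$$\|\kappa_t\|_d\le2^t\exp(O(n^{1-\varepsilon/12})).$$
Moreover, $\kappa_t$ has mean zero in each coordinate. By Lemma 7 and $\binom{dm}{dt}\ge\binom mt^d$,
$$\|\Psi_t\|_d^2\le\binom mt^{2-d}(d-1)^{dt}\|\kappa_t\|_d^2\le\big(4(d-1)^d\delta\big)^t\exp(O(n^{1-\varepsilon/12})).$$
Here we used $\binom mt\ge\delta^{-t}$ and $d\ge3$. Take $\delta$ so small that $4(d-1)^d\delta\le e^{-2}$. Summing over $t>t_0$ gives the bound on $f_2$.

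*Step 3.* Let $X=S\cup\{|\phi_m-\psi_m|>e^{-c_1m/2}\}$. Since $q\ge5$, the set $S$ has measure at most $q\,2^{dm}q^{-(1-\delta)dm}\le e^{-m}$. By Step 1, $X$ has measure at most $2e^{-c_1m}$.

Set $\gamma=c_1/(2d)$, and take $\Omega$ as in Proposition 6(2). Outside $X$ we have $|g_m|\le e^{-c_1m/2}$. On $X$ we have
$$|g_m|\le\phi_m1_\Omega+e^{\gamma m}+|f_1|+|f_2|.$$
Hence
$$\|g_m\|_d\le e^{-c_1m/2}+\|\phi_m1_\Omega\|_d+\|f_2\|_d+2e^{\gamma m}(2e^{-c_1m})^{1/d}.$$
Proposition 6(2) and Step 2 finish the proof. ∎

## 5. From $L^d$ bounds to random matrices

We use the configuration model [2]. Give each of $n$ rows and $n$ columns $d$ half-edges, and match row half-edges to column half-edges by a uniform bijection. Let $A_{ij}$ be the number of edges between row $i$ and column $j$. Call $A$ *simple* if its entries are $0$ or $1$.

The probability that $A$ is simple with zero diagonal is bounded below (see [1]). Conditioning on this event, or on simplicity alone, gives the two models for $M$. So it suffices to prove the bound of Theorem 2 for
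$$\mathbb P(A\text{ simple},\ \dim\ker A\ge k,\ T_k^c).\tag{9}$$

For a set $R$ of $m$ rows, let $A_{-R}$ be $A$ with these rows deleted. For $v\in G^n$, label each half-edge of a row in $R$ by $v_j$, where $j$ is the column it is matched to. Call the resulting vector $v^R\in G^{dm}$. Let $\mathcal D_R$ be the event that $A$ is simple and the rows in $R$ have disjoint supports.

**Lemma 9.** *For every fixed set $R$ of $m\ge0$ rows and every symmetric $f\ge0$ on $G^{dm}$,*
$$\mathbb E\Big[1_{\mathcal D_R}\,q^{-m}\sum_{v\in\ker A_{-R}}f(v^R)\Big]\le\|f\|_d\exp(O(n^{1-\varepsilon/24})).$$
*In particular, taking $R=\emptyset$,*
$$\mathbb E\big[1_{\rm simple}|\ker A|\big]\le\exp(O(n^{1-\varepsilon/24})).\tag{10}$$

*Proof.* Put $L=\lceil n^{\varepsilon/24}\rceil$. Give the rows in $R$ colour $0$. Independently of $A$, give the other rows independent uniform colours in $\{1,\dots,L\}$. Let $\mathcal C$ be the event that no column sends two edges to rows of the same colour.

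A row shares a column with fewer than $d^2$ other rows. So on $\mathcal D_R$,
$$\mathbb P(\mathcal C\mid A)\ge(1-d^2/L)^n=e^{-O(n/L)}.$$
We may therefore replace $1_{\mathcal D_R}$ by $1_{\mathcal C}$ at the cost of a factor $e^{O(n/L)}$.

Condition on the colouring and on the set of column half-edges matched to each colour class. This determines whether $\mathcal C$ holds, and the matchings within the classes remain independent and uniform. On $\mathcal C$, the $m_\ell$ rows of colour $\ell$ use a set $J_\ell$ of $dm_\ell$ distinct columns. The conditional expectation of $q^{-m}\sum_{v\in\ker A_{-R}}f(v^R)$ is then
$$q^{-m}\sum_{v\in G^n}f(v_{J_0})\prod_{\ell=1}^Lp_{m_\ell}(v_{J_\ell})=q^{-n}\sum_{v\in G^n}f(v_{J_0})\prod_{\ell=1}^L\phi_{m_\ell}(v_{J_\ell}).$$
Each column lies in exactly $d$ of the sets $J_\ell$. By (F4) and Proposition 6(1), this is at most $\|f\|_d\exp(O(Ln^{1-\varepsilon/12}))$. ∎

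## 6. Proof of Theorem 2

Put $\rho=8(k(d-2)+1)$. The *weight* of a vector is the size of its support. Neighbourhoods $N(\cdot)$ and distances refer to the bipartite multigraph of $A$. A double edge counts as a cycle.

### 6.1. Small sets

Call a set $J$ of rows, or of columns, *thin* if $|N(J)|\le(d/2+1/8)|J|$.

**Lemma 10.** *There is $\alpha=\alpha(d)\in(0,1/d)$ such that, with probability $1-O(n^{-\rho/8})$, no thin set has size in $[\rho,\alpha n]$.*

*Proof.* With $u=\lfloor(d/2+1/8)t\rfloor$, the expected number of thin sets of size $t\le n/d$ is at most
$$2\binom nt\binom nu(u/n)^{dt}\le C^t(t/n)^{dt-t-u}\le C^t(t/n)^{3t/8}.$$
For $\rho\le t\le\alpha n$, this is at most $(t/n)^{\rho/8}(C\alpha^{1/4})^t$. Choose $\alpha$ with $C\alpha^{1/4}\le1/2$ and sum over $t$. ∎

For each of $A$ and $A^{\mathsf T}$, take the span of its kernel vectors of weight less than $\rho$. Let $s(A)$ be the larger of the two dimensions.

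**Lemma 11.** *For $1\le j\le k$,*
$$\mathbb P(A\text{ simple},\ s\ge j)=O(n^{-j(d-2)}),\qquad\mathbb P(A\text{ simple},\ s\ge j,\ T_j^c)=O(n^{-j(d-2)-1}).$$

*Proof.* By symmetry, consider right kernel vectors. Let $J$ be the union of the supports of $j$ independent kernel vectors of weight less than $\rho$. Put $t=|J|<j\rho$ and $u=|N(J)|$.

Every row in $N(J)$ meets $J$ at least twice, so $u\le dt/2$. The columns in $J$ have rank at most $t-j$, and the supports of a basis chosen among them cover $N(J)$. So $u\le d(t-j)$.

A set with given parameters $t,u$ exists with probability $O(n^{-(dt-t-u)})$. Our two inequalities give
$$dt-t-u\ge\max\{(d-2)t/2,\ dj-t\}\ge j(d-2).$$
This proves the first bound.

The exponent $dt-t-u$ is an integer, and it equals $j(d-2)$ only if $t=2j$ and $u=dj$. In that case a basis consists of $j$ columns with disjoint supports. Every other column of $J$ is a zero-one vector of weight $d$ in their span, so it equals one of them. Since each row in $N(J)$ is covered twice, each basis column is repeated. Thus $T_j$ holds, which proves the second bound. ∎

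### 6.2. Resampling well separated rows

Let $R_0$ consist of the first $m_0=\lfloor n/\log^5n\rfloor$ rows, and let $\mathcal B$ be the bipartite multigraph with $R_0$ deleted. Call a column *open* if it is adjacent to $R_0$. Call it *isolated* if exactly one edge joins it to $R_0$, and its ball of radius $4\rho$ in $\mathcal B$ is a tree containing no other open column.

Let $R=R(A)$ be the set of rows in $R_0$ all of whose neighbours are isolated. The $d|R|$ columns adjacent to $R$ are the *terminals*. Their balls of radius $2\rho$ in $\mathcal B$ are disjoint.

Rematching the half-edges of $R$ to their $d|R|$ partners changes neither $\mathcal B$, nor the isolated columns, nor $R$. Such rematchings therefore partition the configurations into *classes*. Conditional on a class, $A_{-R}$ is fixed and the matching at $R$ is uniform. Either all members of a class are simple or none is.

Call a class *good* if

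* its members are simple;
* $|R_0\setminus R|\le m_0/\log^4n$;
* some member has no thin set of size in $[\rho,\alpha n]$.

Let $\mathcal G$ be the union of the good classes. We claim that
$$\mathbb P(A\text{ simple},\ \mathcal G^c)=O(n^{-k(d-2)-1}).\tag{11}$$

Lemma 10 handles the third condition. For the second, let $X$ count the rows of $R_0$ whose ball of radius $4\rho+2$ in the full graph contains a cycle or another row of $R_0$. Then $|R_0\setminus R|\le X$. Exposing one such ball shows that $\mathbb EX=O(m_0^2/n)=O(m_0/\log^5n)$. A transposition in the matching changes $X$ by $O(1)$. Azuma's inequality for the martingale exposing the matching gives
$$\mathbb P(X>m_0/\log^4n)\le\exp(-cn/\log^{18}n).$$
This proves (11).

**Lemma 12.** *The value of $s$ is constant on a good class. For each member $A$, each of $\ker A$ and $\ker A^{\mathsf T}$ contains at most $q^s$ vectors of weight at most $\alpha n$.*

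*Proof.* We show that every such vector has weight less than $\rho$ and is a kernel vector for all members of the class. Since $2\rho\le\alpha n$, these vectors then form a subspace independent of the member, and the lemma follows.

Let $Av=0$, where $v$ has support $J$ with $|J|\le\alpha n$. Every row meeting $J$ meets it at least twice. Let $t$ be the number of terminals in $J$. From each of them we can take a non-backtracking walk of length $2\rho$ in $\mathcal B$ whose columns all lie in $J$. By isolation these walks are disjoint paths, so $t\le|J|/\rho$.

In every member of the class, therefore,
$$|N(J)|\le d|J|/2+t\le(d/2+1/8)|J|.$$
Since the class is good, $|J|<\rho$. Then $t=0$, so $v$ vanishes on the terminals and is a kernel vector for every member.

Now let $A^{\mathsf T}w=0$, where $w$ has support $I$ with $|I|\le\alpha n$. Put $J=I\setminus R$. Every nonterminal column in $N(J)$ has at least two neighbours in $J$. Let $t$ be the number of terminals in $N(J)$. From each of them we can take a non-backtracking walk of length $2\rho$ in $\mathcal B$ whose rows all lie in $J$. Indeed, the only edge from the terminal to $R_0$ goes to $R$, and no later column on the walk is open.

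Again $t\le|J|/\rho$, so $J$ is thin in every member. Hence $|J|<\rho$ and $t=0$. If $I$ contained a row of $R$, an adjacent terminal would need another neighbour in $I$. That neighbour would lie in $J$, contradicting $t=0$. So $I=J$, and $w$ is a left kernel vector for every member. ∎

### 6.3. Counting the kernel

Fix $\delta\le\alpha/(4d)$ small enough for Proposition 8. Consider a good class $\mathcal F$, put $m=|R|$, and write $\mathbb E_{\mathcal F}$ for the average over the class. By the definition of $\phi_m$,
$$\mathbb E_{\mathcal F}|\ker A|=q^{-m}\sum_{v\in\ker A_{-R}}\phi_m(v^R).$$
Insert the decomposition (8). The term $\phi_m1_S$ contributes $\mathbb E_{\mathcal F}U$, where
$$U=\#\{v\in\ker A:\ v^R\text{ is }\delta\text{-flat}\}.$$
For the term $\psi_m$, expand the condition $A_{-R}v=0$ in characters. Its contribution is
$$\mathbb E_{\mathcal F}\ q^{-n}\sum_{\substack{w\in G^n\\ w_R\ \delta\text{-flat}}}\ \sum_{v\in G^n}e_q(w^{\mathsf T}Av)=\mathbb E_{\mathcal F}V,$$
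where
$$V=\#\{w\in\ker A^{\mathsf T}:\ w_R\text{ is }\delta\text{-flat}\}.$$
Thus
$$\mathbb E_{\mathcal F}|\ker A|\le\mathbb E_{\mathcal F}(U+V+\mathcal E),\qquad\mathcal E:=q^{-m}\sum_{v\in\ker A_{-R}}|g_m(v^R)|.\tag{12}$$

*The error term.* On $\mathcal G$ there are at most $\exp(O(m_0/\log^3n))$ possible sets $R$, each of size at least $n/\log^6n$. The event $\mathcal G\cap\{R(A)=R\}$ implies $\mathcal D_R$. Apply Lemma 9 and Proposition 8 to each possible $R$, and sum:
$$\mathbb E[1_{\mathcal G}\mathcal E]\le\exp\Big(-\frac{cm_0}{\log^2n}+O\Big(\frac{m_0}{\log^3n}+n^{1-\varepsilon/24}\Big)\Big)\le e^{-\sqrt n}.\tag{13}$$

*Vectors of large weight.* Suppose $\mathcal G$ holds and $v$ is counted by $U$, with $a$ the majority value of $v^R$. All but at most $d\delta m<m$ rows of $R$ see only the value $a$. So $da=0$, and $a=0$ because $q>d$. The support of $v$ is therefore adjacent to at most $d\delta m+|R_0\setminus R|\le\alpha m_0/2$ rows of $R_0$. Similarly, if $w$ is counted by $V$, then $w_{R_0}$ is $(\alpha/2)$-flat.

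Define the following counts, which do not refer to $R$.

* $U'$ counts the $v\in\ker A$ of weight greater than $\alpha n$ whose support is adjacent to at most $\alpha m_0/2$ rows of $R_0$.
* $V'$ counts the $w\in\ker A^{\mathsf T}$ of weight greater than $\alpha n$ for which $w_{R_0}$ is $(\alpha/2)$-flat.

By Lemma 12, on $\mathcal G$ we have
$$U+V\le2q^s+U'+V'.\tag{14}$$

The rows of $A$ are exchangeable. So in computing $\mathbb E[1_{\rm simple}(U'+V')]$, we may take $R_0$ to be a uniform $m_0$-set independent of $A$.

By regularity, a set of more than $\alpha n$ columns is adjacent to more than $\alpha n$ rows. Also, a left kernel vector $w$ of weight greater than $\alpha n$ differs from every constant $a$ in at least $\alpha n$ places. For $a=0$ this is the assumption. For $a\ne0$, every column must have a neighbour $i$ with $w_i\ne a$, which requires at least $n/d$ such rows. Hence (F3) and (10) give
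$$\mathbb E[1_{\rm simple}(U'+V')]\le(q+1)e^{-\alpha^2m_0/2}\,\mathbb E[1_{\rm simple}|\ker A|]\le e^{-\sqrt n}.\tag{15}$$

*Conclusion.* By Lemma 12, the event $\mathcal G\cap\{s=j\}$ is a union of classes. Sum (12) over these classes and use (13)–(15):
$$\mathbb E\big[1_{\mathcal G\cap\{s=j\}}|\ker A|\big]\le2q^j\,\mathbb P(\mathcal G,\ s=j)+2e^{-\sqrt n}.$$
For $0\le j<k$, Markov's inequality and Lemma 11 give
$$\mathbb P(\mathcal G,\ s=j,\ \dim\ker A\ge k)=O(q^{j-k}n^{-j(d-2)}).$$
On the rest of the event in (9), either $\mathcal G$ fails or $s\ge k$. By (11) and Lemma 11, that part has probability $O(n^{-k(d-2)-1})$. This proves Theorem 2. ∎

## 7. Proof of Proposition 3

We work directly with $M$, identified with the set of positions of its ones. In the loopless model the diagonal positions are *forbidden*. All other positions are *allowed*.

Let $\Gamma$ be a set of $O(1)$ allowed positions with $\mathbb P(\Gamma\subset M)>0$, and let $(i,j)\notin\Gamma$ be allowed. Suppose $\Gamma$ has $d-x$ positions in row $i$ and $d-y$ positions in column $j$. We claim that
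$$\mathbb P(M_{ij}=1\mid\Gamma\subset M)=\frac{xy}{dn}\big(1+O(1/n)\big).\tag{16}$$

Use the usual switching, which replaces ones at $(i,j)$ and $(i',j')\notin\Gamma$ by ones at $(i,j')$ and $(i',j)$. Among matrices containing $\Gamma$, each one with $M_{ij}=1$ admits $dn-O(1)$ valid switchings. Each one with $M_{ij}=0$ arises from at most $xy$ switchings. So the probability in (16) is $O(1/n)$, for all such $\Gamma,i,j$.

A matrix with $M_{ij}=0$ arises from exactly $xy$ switchings unless it has ones at some $(i,j'),(i',j)\notin\Gamma$ such that $(i',j')$ is a one or is forbidden. By the bound just proved, this exception has conditional probability $O(n^2\cdot n^{-3}+n\cdot n^{-2})=O(1/n)$. Double counting gives (16).

Let $X$ count the subgraphs of the bipartite graph of $M$ that consist of $k$ vertex-disjoint copies of $K_{2,d}$, with the two-vertex sides all among the rows or all among the columns. Then $T_k=\{X\ge1\}$. The number of allowed placements is
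$$\frac2{k!}\Big(\frac{n^{d+2}}{2\,d!}\Big)^k\big(1+O(1/n)\big).$$
By (16), each is present with probability
$$\Big(\frac{(d!)^2\,(d(d-1))^d}{(dn)^{2d}}\Big)^k\big(1+O(1/n)\big).$$
Therefore $\mathbb EX=\frac2{k!}(\theta_dn^{2-d})^k(1+O(1/n))$.

One placement has $k(d-2)$ more edges than vertices. Add the components of a different placement one at a time. A component not already present increases this excess by at least one:

* If it is disjoint from the current graph, the increase is $d-2$.
* Otherwise, every new vertex has at least two new edges, and some new edge has an old endpoint. So there are more new edges than new vertices.

Thus (16) gives $\mathbb E\binom X2=O(n^{-k(d-2)-1})$. The inequalities $\mathbb EX-\mathbb E\binom X2\le\mathbb P(X\ge1)\le\mathbb EX$ complete the proof. ∎

## References

1. E. A. Bender, The asymptotic number of non-negative integer matrices with given row and column sums, *Discrete Math.* 10 (1974).
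2. B. Bollobás, A probabilistic proof of an asymptotic formula for the number of labelled regular graphs, *European J. Combin.* 1 (1980).
3. A. Coja-Oghlan, A. Ergür, P. Gao, S. Hetterich, M. Rolvien, The rank of sparse random matrices, arXiv:1906.05757.
4. S. Eberhard, F. Manners, R. Mrazović, Additive triples of bijections, or the toroidal semiqueens problem, *J. Eur. Math. Soc.* 21 (2019).
5. H. Finner, A generalization of Hölder's inequality and some probability inequalities, *Ann. Probab.* 20 (1992).
6. J. J. F. Fournier, Sharpness in Young's inequality for convolution, *Pacific J. Math.* 72 (1977).
7. Y. He, J. Huang, The oriented Kesten–McKay law for random regular digraphs, arXiv:2609.05297.
8. W. Hoeffding, Probability inequalities for sums of bounded random variables, *J. Amer. Statist. Assoc.* 58 (1963).
9. J. Huang, Invertibility of adjacency matrices for random $d$-regular graphs, *Duke Math. J.* 170 (2021); arXiv:1807.06465.
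10. V. Jain, A. Sah, M. Sawhney, The smallest singular value of dense random regular digraphs, arXiv:2008.04755.
11. H. Liang, K. Yu, T. Yu, Large corank of dense random regular digraphs, arXiv:2610.06788.
12. A. Litvak, A. Lytova, K. Tikhomirov, N. Tomczak-Jaegermann, P. Youssef, The rank of random regular digraphs of constant degree, *J. Complexity* 48 (2018).
13. K. Marton, A simple proof of the blowing-up lemma, *IEEE Trans. Inform. Theory* 32 (1986).
14. A. Mészáros, The distribution of sandpile groups of random regular graphs, *Trans. Amer. Math. Soc.* 373 (2020).
15. A. Montanari, Estimating random variables from random sparse observations, *European Trans. Telecomm.* 19 (2008).
16. H. H. Nguyen, A. Pan, A note on the singularity probability of random directed $d$-regular graphs, arXiv:2308.06461.
17. H. H. Nguyen, M. M. Wood, Cokernels of adjacency matrices of random $r$-regular graphs, preprint (2018).
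18. E. Rio, Moment inequalities for sums of dependent random variables under projective conditions, *J. Theoret. Probab.* 22 (2009).
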